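# A scale-invariant limit at the critical temperature for long-range directed polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove distributional limit theorems at the critical temperature for directed polymers on $\mathbb Z$ in an i.i.d. environment, when the reference walk is attracted to an $\alpha$-stable law with $\alpha$ slightly smaller than one. This model is a lattice counterpart of the KPZ equation in dimension $2+\varepsilon$, whose roughening transition is predicted to be governed by a nontrivial renormalization fixed point. We construct that fixed point: at a fixed temperature, the rescaled partition functions converge to a non-Gaussian, exactly self-similar flow of random measures whose law depends only on $\alpha$. For the polymer started from a point, the quenched law of the endpoint converges to a universal, genuinely random probability measure, and the partition function decays with a universal power. The analysis combines an $L^2$ stability estimate with an exchange of mesoscopic blocks that have equal covariances, following a scheme that Clark developed for hierarchical graphs.

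## 1. Introduction

A random system is *disorder irrelevant* if a sufficiently weak coupling to a random environment does not alter its large-scale behavior. A stronger coupling may still drive it into a strongly disordered phase. In the language of the renormalization group, the two phases should be separated by an unstable *fixed point*: a scale-invariant random object that describes the transition and retains no microscopic details. When the disorder is only barely irrelevant, this fixed point is expected to lie close to the pure system.

A well-known instance is the *directed polymer in a random environment*, or equivalently the KPZ equation, whose marginal transversal dimension is $d=2$. Physicists have predicted since the 1990s that in dimension $2+\varepsilon$ the *roughening transition* is governed by a non-Gaussian fixed point, at which the dynamic exponent keeps its free value and the roughness exponent vanishes [DK, FT, Lä, Wi]. To our knowledge, no such limit has been constructed for a polymer in an i.i.d. environment. The simple random walk does not provide one, since for $d\ge3$ it is still weakly disordered at its critical temperature [JL].

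In this article we construct the fixed point for polymers on $\mathbb Z$ with steps of tail index $\alpha<1$, which have effective dimension $2/\alpha$. We prove that it is universal, and we confirm both exponents for the polymer started from a point. Like the prediction, the results are perturbative: $\alpha$ must be close to one, and we do not compute how close. Related work is discussed in Section 4, after the statements.

## 2. The setup and a statement of the main result

### 2.1 The reference walk

Fix $\theta\in(0,1/4]$ and put $\alpha:=1/(1+\theta)$. Let $S$ be a random walk on $\mathbb Z$ whose step law $p$ is symmetric and satisfies, for some $A\geq 1$,
$$A^{-1}\le(1+|x|)^{1+\alpha}p(x)\le A,\qquad \lim_{x\to\infty}x^{1+\alpha}p(x)\ \text{exists}.\tag{2.1}$$
For example, $p(x)\propto(1+|x|)^{-1-\alpha}$ qualifies with $A$ independent of $\alpha$. The characteristic function obeys $1-\hat p(k)\sim\mathfrak a|k|^\alpha$ as $k\to0$, and we set $\ell_N:=(\mathfrak aN)^{1/\alpha}$.

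Let $p_n$ be the law of $S_n$, and let $g_t$ be the density with Fourier transform $e^{-t|k|^\alpha}$. Convolution with them is denoted by $P_n$ and $G_t$. Two independent walks meet at time $n$ with probability
$$q_n:=\sum_xp_n(x)^2\asymp n^{-1-\theta},$$
as short-range walks would in dimension $2+2\theta$.

### 2.2 Partition functions and the critical window

Let $\omega_{n,x}$ be i.i.d. with mean zero, variance one and all exponential moments. For $\beta\ge0$ put
$$\xi_{n,x}:=\frac{e^{\beta\omega_{n,x}}}{\mathbb E[e^{\beta\omega_{n,x}}]}-1,\qquad \sigma^2\equiv\sigma^2(\beta):=\mathbb E[\xi_{n,x}^2],$$
$$Z_{m,n}(x,y):=\mathbf E\Big[\prod_{m<i\le n}(1+\xi_{i,S_i})\,1_{\{S_n=y\}}\,\Big|\,S_m=x\Big].$$
We write $Z_{m,n}(f,\psi):=\sum_{x,y}f(x)Z_{m,n}(x,y)\psi(y)$ and $W_N:=\sum_yZ_{0,N}(0,y)$. The $L^2$ threshold $\beta_2$ is defined by
$$\sigma^2(\beta_2)=\sigma_c^2:=\Big(\sum_{n\ge1}q_n\Big)^{-1}\asymp\theta,$$
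which has a unique solution when $\theta$ is small. For $r\in\mathbb R$ we consider inverse temperatures $\beta_N$ such that
$$\frac{\ell_N}{N}\big(\sigma_c^{-2}-\sigma^{-2}(\beta_N)\big)\longrightarrow r .\tag{2.2}$$
This is a window of width $N^{-\theta}$ around $\beta_2$. The constant choice $\beta_N\equiv\beta_2$ gives $r=0$. For real $N\ge1$ and $0\le s<t$, define a random measure on $\mathbb R^2$ by
$$\mathcal Z^N_{s,t}(\phi,\psi):=\frac1{\ell_N}\sum_{x,y}\phi(x/\ell_N)\,Z_{\lfloor Ns\rfloor,\lfloor Nt\rfloor}(x,y)\,\psi(y/\ell_N).$$

### 2.3 The main result

Let $\mathcal U^r$ be the measure on $[0,\infty)\times\mathbb R$, constructed in Section 8.2, such that for large $\lambda$
$$\int e^{-\lambda l+ikz}\,\mathcal U^r(dl,dz)=\frac1{\Psi(\lambda,k)-r},\qquad\Psi(\lambda,k):=\int_0^\infty\!\!\int g_t(x)^2\big(1-e^{-\lambda t}\cos kx\big)\,dx\,dt .$$

**Theorem 2.1.** *There is a $\theta_0>0$, depending only on $A$ and the law of $\omega$, such that the following holds for $\theta<\theta_0$. Under (2.2), the family $(\mathcal Z^N_{s,t})_{s<t}$ converges in finite-dimensional distributions, for the vague topology, to a family $(\mathcal Z^r_{s,t})_{s<t}$. The law of the limit depends only on $\alpha$ and $r$, and it has properties (I)–(IV) for test functions in $C_c(\mathbb R)$.*

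*(I) Measures attached to time intervals with disjoint interiors are independent.*

*(II) The mean of $\mathcal Z^r_{s,s+t}(\phi,\psi)$ is $\int\phi\,G_t\psi$, and its covariance with $\mathcal Z^r_{s,s+t}(\phi',\psi')$ is*
$$\int_{l<t}\mathcal U^r(dl,dz)\int_0^{t-l}\!da\int dx\;\big(G_a\phi\,G_a\phi'\big)(x)\,\big(G_{t-l-a}\psi\,G_{t-l-a}\psi'\big)(x+z).\tag{2.3}$$

*(III) For $c>0$ and $\phi_c:=\phi(c^{-1/\alpha}\,\cdot)$, there is a joint equality in law*
$$c^{-1/\alpha}\mathcal Z^r_{cs,ct}(\phi_c,\psi_c)\overset d=\mathcal Z^{c^\theta r}_{s,t}(\phi,\psi).$$

*(IV) For $s<t<u$, the following limit holds in $L^2$:*
$$\mathcal Z^r_{s,u}(\phi,\psi)=\lim_{\delta\downarrow0}\int\phi(x)\,\mathcal Z^r_{s,t-\delta}(dx,dy)\,g_{2\delta}(x'-y)\,\mathcal Z^r_{t+\delta,u}(dx',dy')\,\psi(y').$$

**Remark 2.2.** By (III), $\mathcal Z^0$ is a fixed point of the rescaling, and $r$ parametrizes an unstable direction with exponent $\theta$. For nonzero $\phi,\psi\ge0$, the variable $\mathcal Z^0_{s,t}(\phi,\psi)$ is nonnegative and has positive variance (Lemma 6.1), so it is not Gaussian.

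## 3. A limit theorem for the polymer started from a point

Theorem 2.1 averages over the starting point. The original model does not, and it accumulates fluctuations on every scale between $1$ and $N$. Its quenched endpoint law is $\mu_N(y):=Z_{0,N}(0,y)/W_N$.

**Theorem 3.1.** *Let $\theta<\theta_0$ and $\beta=\beta_2$.*

*(I) The image of $\mu_N$ under $y\mapsto y/\ell_N$ converges in distribution to a random probability measure $\boldsymbol\mu$ on $\mathbb R$. The law of $\boldsymbol\mu$ depends only on $\alpha$, and $\boldsymbol\mu$ is not almost surely constant.*

*(II) There is a $\zeta>0$, depending only on $\alpha$, such that*
$$\frac{\mathbb E[\log W_N]}{\log N}\longrightarrow-\zeta\qquad\text{and}\qquad\operatorname{Var}(\log W_N)=O(\log N).$$

**Remark 3.2.** The martingale $W_N$ is bounded in $L^2$ for $\beta<\beta_2$, whereas (II) gives $W_N=N^{-\zeta+o(1)}$ in probability at $\beta_2$. Thus $\beta_2$ is the transition point $\beta_c$, which justifies our terminology.

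**Remark 3.3.** Part (I) says that the dynamic exponent has its free value $z=\alpha$, although the quenched stable limit theorem fails. The variance bound in (II) says that the roughness exponent is $\chi=0$.

## 4. Further discussion

Nontrivial limits of the normalized partition functions are known in recurrent settings, with $\beta$ tending to zero. Alberts, Khanin and Quastel [AKQ] treated the simple walk on $\mathbb Z$, and Caravenna, Sun and Zygouras [CSZ1] treated stable walks with $\alpha>1$. At marginality, Clark [Cl] proved convergence in the critical window on hierarchical graphs. On $\mathbb Z^2$ the corresponding limit is the critical stochastic heat flow of [CSZ3]; see [Ts, DHP] for characterization and universality results. None of these limits is invariant under rescaling, which moves the coupling parameter.

In the transient case, Junk and Lacoin [JL] show that weak disorder holds at $\beta_c$ whenever $\beta_c>\beta_2$. They prove this inequality for $\theta>1/2$ and expected it for every $\theta>0$; small $\theta$ turns out to behave differently. For the simple walk with $d\ge3$, Lacoin [La] shows that the transition has infinite order and raises the problem of finding a nontrivial near-critical limit. We say nothing about that walk. Mueller and Tribe [MT] constructed a scale-invariant solution of a stochastic heat equation in $d\ge3$. There, the invariance is built into a long-range correlated noise and holds for an interval of couplings.

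Our proof of Theorem 2.1 follows the two-step scheme of [Cl]. First, an $L^2$ estimate controls how much the partition function changes when its blocks are simplified. Second, the simplified blocks are replaced by others with the same variance, at an error that beats the sensitivity of the system to a single block. In [Cl] the blocks are nearly Gaussian because the coupling vanishes on small scales. Here the coupling is the same on every scale, so we exchange thin time slabs instead, using the small influence of each slab.

Several other ideas are borrowed:

- Lindeberg exchanges for the two-dimensional flow appear in [CSZ3] and, along the time direction, in [Ts].
- The product in (IV) is modeled on [CM].
- The collision expansion in Section 9 follows [CSZ2, CZ], and Hilbert-type kernels enter such expansions in [DFT, GQT].
- Propagating an energy bound along the polymer, as in Section 10, is an idea of Berger and Nakajima [BN].
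- Section 11 uses the classical link between loss of memory and the second exterior power of a random matrix product.

## 5. Notation and organization

**Notation.** Constants $C,c>0$ depend only on $A$, the law of $\omega$ and the order of the moment considered. In particular they are *independent of $\theta$*, unless written $C_\theta$. Sections 6.2, 7.2 and 8.2 are exceptions: there $\theta$ is fixed, and constants may depend on it, on $r$ and on the test functions. The threshold $\theta_0$ is decreased finitely many times. We write $\mathcal F_n$ for the $\sigma$-algebra generated by the environment up to time $n$.

Assumption (2.1) gives $c|k|^\alpha\le1-|\hat p(k)|\le1-\hat p(k)\le C|k|^\alpha$ on $[-\pi,\pi]$. Fourier inversion and the truncation inequality then give, for $n\geq1$,
$$\begin{gathered}cn^{-1-\theta}\le q_n\le\|p_n\|_\infty\le Cn^{-1-\theta},\qquad |p_n(x)-p_n(y)|\le C|x-y|\,n^{-2-2\theta},\\ \mathbf P(|S_n|>R)\le CnR^{-\alpha},\qquad \mathbf E|S_n|^{1/2}\le Cn^{(1+\theta)/2}.\end{gathered}\tag{5.1}$$
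We also use the local limit theorem: if $n/N\to t>0$, then $\ell_Np_n(\lfloor\ell_N\,\cdot\rfloor)\to g_t$ uniformly and in $L^1$.

Expanding the product in $Z_{0,T}(f,\psi)$ gives an orthogonal sum $\sum_\Gamma Z_\Gamma$ over the sets $\Gamma\subset\{1,\dots,T\}$ of times at which a factor $\xi$ is chosen. For $\Gamma=\{n_1<\dots<n_k\}$,
$$\mathbb E[Z_\Gamma^2]\le\|\psi\|_\infty^2\,\|P_{n_1}f\|_2^2\;\sigma^{2k}\prod_{i=2}^kq_{n_i-n_{i-1}}.\tag{5.2}$$
To *switch off* the noise on a set of times is to put $\xi=0$ there. This is a conditional expectation, and it deletes the terms for which $\Gamma$ meets that set.

Let $\mathsf q(n,x):=p_n(x)^21_{\{n\ge1\}}$. Define $U:=\sum_{k\ge0}\sigma^{2k+2}\mathsf q^{*k}$, with convolution in space and time, and $U(n):=\sum_xU(n,x)$. Then
$$\operatorname{Var}Z_{0,T}(f,\psi)=\sum_{1\le a\le b\le T}\sum_{x,y}(P_af)(x)^2\,U(b-a,y-x)\,(P_{T-b}\psi)(y)^2.\tag{5.3}$$

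**Article organization.**

- Section 6 proves Theorem 2.1 after stating Lemmas 6.1–6.3, which are proved in Sections 8 and 9.
- Section 7 proves Theorem 3.1 after stating Propositions 7.1 and 7.2, which are proved in Sections 10 and 11.

## 6. Uniqueness and universality of the limiting flow

### 6.1 Three lemmas

Call $\gamma\in[0,1]$ *admissible* if $\sigma^2\le2\sigma_c^2$ and $\sigma_c^{-2}-\sigma^{-2}\le c_0\theta^{-1}\gamma^\theta$, where $c_0$ is fixed in Lemma 8.1. We may take $\gamma=0$ at $\beta_2$, and $\gamma=O(1/N)$ under (2.2).

**Lemma 6.1.** *Assume (2.2). For $\phi,\phi'\in C_c$ and $\psi,\psi'\in C_b$, the means and covariances of $\mathcal Z^N_{s,s+t}$ converge to those in (II) of Theorem 2.1. The limiting variance is positive if $\phi\ge0$ and neither $\phi$ nor $\psi$ vanishes identically.*

**Lemma 6.2** ($L^2$ stability). *Let $\gamma$ be admissible. If $Z'$ is obtained from $Z_{0,T}$ by switching off the noise on $M$ intervals of length at most $D$, then*
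$$\mathbb E\big[(Z_{0,T}(f,\psi)-Z'(f,\psi))^2\big]\le C_\theta\,e^{2\gamma T}M\,T^{2\theta}D^{1-\theta}\,\|f\|_1\|f\|_\infty\|\psi\|_\infty^2 .$$

**Lemma 6.3.** *Let $\gamma$ be admissible, $2\le h\le100$, and $f\ge0$ with $\|f\|_1\le1$. Let $Z$ be $Z_{0,T}$ with the noise switched off on an arbitrary set of times. For $\theta<\theta_0$,*
$$\mathbb E[Z(f,1)^h]\le1+Ce^{\gamma T}\,T\|f\|_\infty^\alpha,$$
$$\mathbb E\big[(Z(f,\psi)-\mathbb EZ(f,\psi))^4\big]\le Ce^{\gamma T}\big(T\|f\|_\infty^{\alpha}\big)^2\|\psi\|_\infty^4 .$$

### 6.2 Proof of Theorem 2.1

**(a) Setting up.** Fix finitely many intervals $[s_j,t_j]$ and nonnegative $\phi_j,\psi_j\in C_c$. The vectors $V_N:=(\mathcal Z^N_{s_j,t_j}(\phi_j,\psi_j))_j$ have bounded means and are therefore tight. Take two models satisfying the hypotheses with the same $\alpha$ and $r$; they may coincide. Let $V$ and $V'$ be subsequential limits for these two models.

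Product test functions determine the law of a random measure. It therefore suffices to prove $\mathbb E\Phi(V)=\mathbb E\Phi(V')$ for every $\Phi\in C^3_b$.

For small $\varepsilon>0$, choose $u_0<\dots<u_M$ containing all the $s_j,t_j$, with spacings in $[\varepsilon/2,\varepsilon]$ and $M\le C/\varepsilon$. Put $\delta:=\varepsilon^2$, and call $[u_{i-1}+\delta,u_i-\delta]$ the $i$th *slab*.

**(b) Separating the slabs.** Let $V_N^\varepsilon$ be $V_N$ with the noise switched off outside the slabs. Lemma 6.2, applied with $T=O(N)$, $D=O(\delta N)$ and $\|f\|_\infty=O(N^{-1-\theta})$, gives
$$\limsup_N\mathbb E|V_N-V_N^\varepsilon|^2\le C\varepsilon^{-1}\delta^{1-\theta}\le C\varepsilon^{1/2}.\tag{6.1}$$
Along a further subsequence, the measures $\mathcal Z^N_{u_{i-1}+\delta,u_i-\delta}$ converge jointly to independent random measures $\Xi_i$. Define the kernels $T_i:=G_\delta\,\Xi_i\,G_\delta$. Then $V_N^\varepsilon$ converges in law to the vector $V^\varepsilon$ with components
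$$\langle\phi_j,T_{k+1}\cdots T_{k'}\psi_j\rangle,\qquad\text{where }[s_j,t_j]=[u_k,u_{k'}].$$
Indeed, a component of $V_N^\varepsilon$ is an integral against the product of the slab measures, and the integrand converges locally uniformly by the local limit theorem. The contribution from outside a large compact set has uniformly small expectation, since the rescaled walk is tight.

By Lemmas 6.1 and 6.3, the measures $\mathbb E[\Xi_i]$ and $\mathbb E[\Xi_i\otimes\Xi_i]$ are the same for the two models. Lemma 6.3 and Fatou's lemma also give
$$\mathbb E\big[(\Xi_i(f,\tilde f)-\mathbb E\,\Xi_i(f,\tilde f))^4\big]\le C\varepsilon^2\,(\|f\|_1+\|f\|_\infty)^4\,\|\tilde f\|_\infty^4\tag{6.2}$$
for nonnegative $f,\tilde f\in C_c$. By monotone approximation, (6.2) extends to nonnegative $f\in C_b\cap L^1$ and $\tilde f\in C_b$.

**(c) The sensitivity to one slab.** Put $h=100$, and consider the function $F:=\phi_jT_{k+1}\cdots T_{i-1}$. We claim that
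$$\mathbb E\|F\|_1^h\le C,\qquad\mathbb E\|F\|_h^h\le C/\delta.\tag{6.3}$$
These norms are lower semicontinuous under vague convergence, so it suffices to prove the lattice versions. The first follows directly from Lemma 6.3.

For the second, let $Z(x,y)$ be the lattice kernel corresponding to $T_{k+1}\cdots T_{i-1}$, and set $w(y):=\sum_xZ(x,y)$. For $\phi\geq 0$, Jensen's inequality gives
$$\Big(\sum_x\phi(x)Z(x,y)\Big)^h\le w(y)^{h-1}\sum_x\phi(x)^hZ(x,y).$$
By translation invariance, the sum over $y$ of the right side has expectation $\|\phi\|_h^h\,\mathbb E[w(0)^h]$. After time reversal, $w(0)$ is a partition function whose first $\delta N+O(1)$ steps carry no noise. Lemma 6.3 and (5.1) give $\mathbb E[w(0)^h]\le C/\delta$, which proves (6.3).

Let $f:=FG_\delta$. Hölder's inequality gives $\|f\|_\infty\le C\delta^{-(1+\theta)/h}\|F\|_h$. Hence
$$\mathbb E\big[(\|f\|_1+\|f\|_\infty)^3\big]\le C\delta^{-7/h}.\tag{6.4}$$
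The same argument bounds $\mathbb E\|\tilde f\|_\infty^3$ by $C\delta^{-7/h}$ for $\tilde f:=G_\delta T_{i+1}\cdots T_{k'}\psi_j$. Both bounds are trivial when the product of kernels is empty.

**(d) Exchanging the slabs.** Replace the slab measures of the first model by independent ones from the second model, one at a time, starting with the last. When slab $i$ is exchanged, the earlier slabs come from the first model and the later slabs from the second. Each component that involves slab $i$ has the form $\Xi_i(f,\tilde f)$. Here $f$ and $\tilde f$ are as in (c), and they are independent of each other and of slab $i$.

Condition on the other slabs, and expand $\Phi$ to second order around the conditional mean. The terms of order at most two agree for the two models. By (6.2) and (6.4), the expected remainder is at most $C\varepsilon^{3/2}\delta^{-14/h}$. Summing over $i$ and using (6.1),
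$$|\mathbb E\Phi(V)-\mathbb E\Phi(V')|\le C\varepsilon^{1/4}+C\varepsilon^{1/2-28/100}.$$
Letting $\varepsilon\to0$ proves convergence and universality.

**(e) Properties of the limit.** Property (I) is inherited from the lattice, and (II) follows from Lemmas 6.1 and 6.3. For (III), note that a temperature with parameter $r$ at scale $N$ has parameter $c^\theta r$ at scale $cN$. For (IV), apply Lemma 6.2 with a single interval, pass to the limit as in (b), and use Fatou's lemma. The squared $L^2$ error is $O(\delta^{1-\theta})$. ∎

## 7. The polymer started from a point

### 7.1 Two propositions

In Sections 7, 10 and 11 we take $\beta=\beta_2$ and $\theta<\theta_0$. Define
$$Z^{(m)}_n(\psi):=Z_{m,n}(p_m,\psi).$$
This is the partition function started from the origin with the noise switched off up to time $m$. The first proposition says that its total mass decays slowly. The second says that the early noise is forgotten, up to a scalar factor, at a much faster rate.

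**Proposition 7.1.** *For $m\ge0$ and $n\ge m\vee1$,*
$$\mathbb E\big[Z^{(m)}_n(1)^{-1/10}\big]\le C\Big(\frac n{m\vee1}\Big)^{1/1000}.$$

**Proposition 7.2.** *Let $1\le m\le n\le t\le3n$, $m':=\lfloor m/2\rfloor$ and $\|\psi\|_\infty\le1$. Then*
$$D:=Z^{(m')}_t(\psi)\,Z^{(m)}_n(1)-Z^{(m)}_t(\psi)\,Z^{(m')}_n(1)$$
*satisfies $\mathbb E|D|\le C_\theta(m/n)^{1/16}$.*

### 7.2 Proof of Theorem 3.1

**(a) Telescoping over scales.** For $N\ge2$ put $m_j:=\lfloor2^{-j}N\rfloor$ and $n:=m_1$. For $j\ge1$ define
$$Y^j(\psi):=\frac{Z^{(m_j)}_N(\psi)}{Z^{(m_j)}_n(1)},\qquad Y(\psi):=\frac{Z^{(0)}_N(\psi)}{W_n},\qquad\Lambda^j_N:=\log Y^j(1),\qquad\Lambda_N:=\log Y(1).$$
Then $Y^j=Y$ for large $j$, and $\mu_N(\psi)=Y(\psi)/Y(1)$.

Let $D$ be the determinant of Proposition 7.2 with $m=m_j\geq1$ and $t=N$. Let $\Pi$ be a product of two of the total masses $Z^{(m_i)}_u(1)$, with $i\in\{j,j+1\}$ and $u\in\{n,N\}$. Proposition 7.1 gives $\mathbb E[\Pi^{-1/20}]\le C2^{j/1000}$. With $s:=1/21$, Hölder's inequality yields
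$$\mathbb E\big[(\tilde D/\Pi)^s\big]\le(\mathbb E|D|)^s\,\big(\mathbb E[\Pi^{-1/20}]\big)^{1-s}\le C2^{-j/336+j/1000}\tag{7.1}$$
both for $\tilde D=|D|$ and for $\tilde D=\mathbb E[\,|D|\mid\mathcal F_n]$.

Now $Y^{j+1}(\psi)-Y^j(\psi)=D/\Pi$ for an $\mathcal F_n$-measurable choice of $\Pi$. Summing (7.1) over scales, we get, uniformly in $N$ and $\|\psi\|_\infty\le1$,
$$\mathbb E\big[|Y(\psi)-Y^j(\psi)|^s\big]\le\mathbb E\Big[\mathbb E\big[|Y(\psi)-Y^j(\psi)|\,\big|\,\mathcal F_n\big]^s\Big]\le C2^{-cj}.\tag{7.2}$$
Since $|\log(x/y)|\le|x-y|(x^{-1}+y^{-1})$, the bound (7.1) also gives $\mathbb E|\Lambda_N^{j+1}-\Lambda_N^j|^s\le C2^{-cj}$. The total masses have mean one, so Proposition 7.1 gives $\|\Lambda_N^j\|_4\le Cj$. Interpolating between these two bounds and summing,
$$\|\Lambda_N-\Lambda_N^j\|_2\le C2^{-cj},\qquad\sup_N\|\Lambda_N\|_2<\infty.\tag{7.3}$$

**(b) Convergence of the endpoint law.** For $\psi\in C_b$ write $\psi_N:=\psi(\cdot/\ell_N)$. Fix $j\ge2$ and put $\delta:=2^{-j}$. By Theorem 2.1,
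$$Y^j(\psi_N)\Longrightarrow\frac{\mathcal Z^0_{\delta,1}(g_\delta,\psi)}{\mathcal Z^0_{\delta,1/2}(g_\delta,1)},$$
jointly for finitely many $\psi$. Here we use the local limit theorem, and we approximate the test functions by compactly supported ones using first moments. The limiting total masses are positive by Proposition 7.1.

By (7.2) and (7.3), $(Y(\psi_N),Y(1))$ converges in law to a limit that depends only on $\alpha$ and has a positive second coordinate. Hence $\mu_N(\psi_N)$ converges in law.

For tightness, apply (7.2) to $\psi=1_{\{|x|>R\ell_N\}}$. Since $\mathbb E[Z_N^{(m_j)}(\psi)]\le CR^{-\alpha}$, we may choose first $j$ and then $R$ to make $\mu_N(\psi)$ small with probability close to one. This proves the convergence in (I).

**(c) The logarithm of the partition function.** For fixed $j\geq2$, the variables $\Lambda_N^j$ converge in law and are bounded in $L^4$. By (7.3), $\mathbb E[\Lambda_N]$ converges to a limit that depends only on $\alpha$. Call this limit $-\zeta\log2$. We have
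$$\log W_N=\log W_1+\sum_{i\geq0:\;m_i\ge2}\Lambda_{m_i},$$
so $\mathbb E[\log W_N]/\log N\to-\zeta$.

The variable $\Lambda^j_{m_i}$ uses only the noise after time $m_{i+j}$, so it is independent of $\Lambda_{m_{i+j}}$. By (7.3),
$$|\operatorname{Cov}(\Lambda_{m_i},\Lambda_{m_{i+j}})|\le C2^{-cj},$$
and the variance bound follows.

**(d) Each scale produces fluctuations.** Fix a nonzero $\psi\in C_b$. By (b), we can choose $R$ so that the event
$$\mathcal A:=\{\mu_n([-R\ell_N,R\ell_N])\ge1/2\}$$
has probability at least $1/2$ for all $N$. Note that $Y(\psi_N)=Z_{n,N}(\mu_n,\psi_N)$. We claim that for large $N$, on $\mathcal A$,
$$\mathbb E\Big[\big|Y(\psi_N)-\mathbb E[Y(\psi_N)\mid\mathcal F_n]\big|\,\Big|\,\mathcal F_n\Big]\ge c.\tag{7.4}$$
By Jensen's inequality we may switch off the noise up to time $n':=\lfloor3N/4\rfloor$. This leaves $Z_{n',N}(f,\psi_N)$ with $f=P_{n'-n}\mu_n$.

We have $f\le C/\ell_N$ everywhere, so Lemma 6.3 bounds the centered fourth moment. On $\mathcal A$, the local limit theorem gives $f\ge c/\ell_N$ on $[-\ell_N,\ell_N]$. The expression (5.3) is increasing in $f\ge0$, so Lemma 6.1 bounds the variance from below. The inequality $\mathbb E|X|\ge(\mathbb EX^2)^{3/2}(\mathbb EX^4)^{-1/2}$ now proves (7.4).

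**(e) Nontriviality.** A nonnegative variable $X$ with mean one satisfies
$$\mathbb E\sqrt X=1-\tfrac12\mathbb E(\sqrt X-1)^2\le1-\tfrac18(\mathbb E|X-1|)^2.$$
Thus (7.4) with $\psi=1$ gives $\mathbb E\sqrt{Y(1)}\le1-c$. Then $\mathbb E[\Lambda_N]\le2\log(1-c)$, so $\zeta>0$.

Suppose that $\boldsymbol\mu$ were deterministic. Choose a nonzero $\psi\in C_b$ with $\|\psi\|_\infty\le1$ and $\boldsymbol\mu(\psi)=0$. Then $Y(\psi_N)\to0$ in probability. For every $j$ and $L>0$,
$$|Y(\psi_N)|\le|Y(\psi_N)|\wedge L+|Y(\psi_N)-Y^j(\psi_N)|+Y^j(1)^2/L.$$
For fixed $j$, the variables $\mathbb E[Y^j(1)^2\mid\mathcal F_n]$ are tight, by Lemma 6.3 and Proposition 7.1. Take conditional expectations and use (7.2). Letting $N$, then $L$, then $j$ tend to infinity shows that $\mathbb E[\,|Y(\psi_N)|\mid\mathcal F_n]\to0$ in probability. This contradicts (7.4). ∎

## 8. Second-moment estimates

### 8.1 Renewal bounds

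The function $K(n):=\sigma_c^2q_n$ is a probability on $\mathbb N$. By (5.1), $K(n)\le C\theta n^{-1-\theta}$ and $\bar K(n):=\sum_{i>n}K(i)\asymp(n+1)^{-\theta}$. Let $\tau$ be the renewal process with increments distributed as $K$, and put $u(n):=\mathbf P(n\in\tau)$. At $\beta_2$ we have $U(n)=\sigma_c^2u(n)$.

**Lemma 8.1.** *(i) There is a $c_0>0$ such that, for admissible $\gamma$ and all $L\ge1$,*
$$\sum_{l\le L}e^{-\gamma l}U(l)\le C\theta L^\theta.$$
*In particular, $\sum_{l\le L}u(l)\le CL^\theta$.*

*(ii) For $n\ge0$ and $a\ge1$, the probability that the first point of $\tau$ after $n$ is $n+a$ satisfies*
$$H(n,a):=\sum_{l=0}^nu(l)K(n-l+a)\le C\theta\,(n+1)^{\theta-1}a^{-\theta}.$$

*Proof.* (i) Put $\nu:=\gamma+1/L\le2$. By (5.1), $\sum_nq_n(1-e^{-\nu n})\ge2c_0\theta^{-1}\nu^\theta$ for a suitable $c_0$. Admissibility gives
$$\sum_le^{-\nu l}U(l)=\Big(\sigma^{-2}-\sum_nq_ne^{-\nu n}\Big)^{-1}\le c_0^{-1}\theta\,\nu^{-\theta},$$
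and (i) follows.

(ii) Differentiating the generating function of $u$ gives
$$l\,u(l)=\sum_{i+j+k=l}u(i)\,jK(j)\,u(k).$$
Moreover, $jK(j)\le C\theta\bar K(j)$ and $u*\bar K\equiv1$. Hence $u(l)\le C\theta\,l^{\theta-1}$ for $l\ge1$.

In the sum defining $H$, the terms with $l\le n/2$ contribute at most $C(n+1)^\theta\,\theta\,(n+a)^{-1-\theta}$. The others contribute at most $C\theta(n+1)^{\theta-1}\bar K(a-1)$. Both are within the stated bound. ∎

### 8.2 Proof of Lemma 6.1

The means converge by the local limit theorem. Consider the measures
$$\mathcal U_N:=\frac N{\ell_N}\sum_{n,x}U(n,x)\,\delta_{(n/N,\,x/\ell_N)}.$$
The reciprocal of the Laplace–Fourier transform of $\mathcal U_N$ is
$$\frac{\ell_N}N\sum_{n\ge1}\sum_xp_n(x)^2\big(1-e^{-\lambda n/N}\cos(kx/\ell_N)\big)-\frac{\ell_N}N\big(\sigma_c^{-2}-\sigma^{-2}\big).$$
Since $1-\hat p(k/\ell_N)^n\le C|k|^\alpha n/N$, the sum over $x$ is at most $C_{\lambda,k}\,n^{-1-\theta}\min(1,n/N)$. By the local limit theorem and dominated convergence, the display converges to $\Psi(\lambda,k)-r$.

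The function $\Psi$ is continuous, and $\Psi(\lambda,0)=c\lambda^\theta$. The continuity theorem shows that, for large $\lambda$, the measures $e^{-\lambda l}\mathcal U_N$ converge weakly. This defines $\mathcal U^r$.

By the polarized form of (5.3), the covariance is the integral against $\mathcal U_N$ of a Riemann sum for the inner integral in (2.3). These sums are uniformly bounded, vanish for $l>t+o(1)$, and converge locally uniformly to a continuous function of $(l,z)$. The covariance therefore converges to (2.3).

Under the last assumption of the lemma, the inner integral is positive for every $l<t$. The measure $\mathcal U^r$ charges $\{l<t\}$, because its Laplace transform decays only like $\lambda^{-\theta}$. Hence the limiting variance is positive. ∎

### 8.3 Proof of Lemma 6.2

We must sum (5.2) over the sets $\Gamma$ that meet one of the intervals. Fix such an interval $(m,m+D]$, and use $\|P_{n_1}f\|_2^2\le\|f\|_1\|f\|_\infty$. Decompose $\Gamma$ at its first point $n$ in the interval. The sum of the remaining factors is at most
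$$\sum_{n=m+1}^{m+D}\Big(1+\sum_{a\le b\le m}U(b-a)\,q_{n-b}\Big)\sum_{l\le T}U(l)\le C_\theta\,e^{2\gamma T}T^{2\theta}\sum_{n=m+1}^{m+D}(n-m)^{-\theta},$$
by Lemma 8.1(i). The last sum is at most $CD^{1-\theta}$. Adding over the $M$ intervals completes the proof. ∎

## 9. Proof of Lemma 6.3

**(a) The collision expansion.** Assume $\|\psi\|_\infty\le1$. The sums estimated below are increasing in $f$. By adding thinly spread mass, which at most doubles $\|f\|_\infty$, we may assume that $f$ is a probability. Put $L:=\|f\|_\infty^{-\alpha}\ge1$.

Take $h$ independent walks $S^1,\dots,S^h$ with initial law $f$. At each time $n$, expand
$$\mathbb E\prod_i(1+\xi_{n,S^i_n})=\sum_{J\subset\{1,\dots,h\}}\mathbb E\prod_{i\in J}\xi_{n,S_n^i}.$$
A singleton $J$ contributes zero. A pair $\{i,j\}$ contributes $\sigma^21_{\{S^i_n=S^j_n\}}$. A larger set contributes zero unless each of its walks shares a site with another of its walks. In that case it contributes at most $\mathbb E|\xi|^{|J|}\le C\theta$ in absolute value. Switching off noise only deletes terms.

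List the nonempty sets $J$ chronologically and group them into *stretches*. A stretch is either a maximal run of one and the same pair, or a single occurrence of a larger set. We call the latter *multiple*. Let stretch $i$ have label $J_i$, first time $a_i$ and last time $b_i$. Put
$$b_0:=-L,\qquad d_i:=a_i-b_{i-1},\qquad l_i:=b_i-a_i.$$

**(b) The probability of a stretch.** Condition on all walks up to time $b_{i-2}$, and on the walks in $J_{i-1}$ up to time $b_{i-1}$. This decides the constraints of the earlier stretches and leaves the walks independent. When $i=1$ nothing is revealed, and when $i=2$ only the walks in $J_1$ are. Note that $\|P_af\|_\infty\le C(a+L)^{-1-\theta}$.

The coincidence required at time $a_i$ always has conditional probability at most $Cd_i^{-1-\theta}$. If $J_{i-1}$ is a pair, then $J_i$ contains a walk $j\notin J_{i-1}$, which has been unobserved since $b_{i-2}$. The bound then improves to
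$$C(d_{i-1}+l_{i-1}+d_i)^{-1-\theta}.\tag{9.1}$$
If stretch $i$ is multiple, then for any $j\in J_i$, two walks in $J_i\setminus\{j\}$ must also coincide. Integrating over walk $j$ first shows that this gives an additional factor $Cd_i^{-1-\theta}$.

If instead stretch $i-1$ is multiple, we combine its additional factor with $Cd_i^{-1-\theta}$. Since $l_{i-1}=0$ and $d_{i-1}d_i\ge(d_{i-1}+d_i)/2$, the product is again bounded by (9.1).

Finally, summing over the later collisions inside a pair stretch, with their weights $\sigma^2$, gives $U(l_i)$.

**(c) Summation.** Put $v(l):=e^{-\gamma l}U(l)+\theta1_{\{l=0\}}$. By (b), the terms with $k$ stretches have total absolute value at most
$$\Sigma_k:=e^{\gamma T}C^k\sum d_1^{-1-\theta}\prod_{i=1}^kv(l_i)\prod_{i=1}^{k-1}(d_i+l_i+d_{i+1})^{-1-\theta}.$$
The sum runs over $d_1-L,d_2,\dots,d_k\in\{1,\dots,T\}$ and $0\le l_i\le T$. Lemma 8.1(i) and a dyadic decomposition give
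$$\sum_lv(l)(d+l)^{-1-\theta}\le C\theta/d.$$
Therefore
$$\Sigma_k\le e^{\gamma T}(C\theta)^k\,T^\theta\sum_{d_1,\dots,d_k}d_1^{-1-\theta}\prod_{i=1}^{k-1}\frac1{d_i+d_{i+1}}.$$
For $k\ge2$, insert the factor $(T/d_k)^{1/2}\ge1$ and repeatedly apply
$$\sum_{d'\ge1}\frac{(d')^{-1/2}}{d+d'}\le\pi d^{-1/2}.$$
The sum over $d_2,\dots,d_k$ is then at most
$$\pi^{k-2}\sum_{d_2\le T}\frac{(T/d_2)^{1/2}}{d_1+d_2}\le\pi^{k-1}\min\big((T/d_1)^{1/2},\,T/d_1\big).$$
We conclude that $\Sigma_1\le Ce^{\gamma T}T/L$. For $k\ge2$,
$$\Sigma_k\le e^{\gamma T}(C\theta)^k\min\big(T/L,\,(T/L)^2\big).$$
The series converges for small $\theta$, and this proves the first bound.

In the centered fourth moment, each of the four walks must belong to some label. A term with $k=1$ is therefore a multiple stretch, and it carries the additional factor from (b). Such terms contribute at most $CTL^{-2}\le C(T/L)^2$. This proves the second bound. ∎

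## 10. Proof of Proposition 7.1

**(a) An energy.** For a finite measure $\mu$ on $\mathbb Z$ define
$$\mathcal E_n(\mu):=n^\theta\sum_{a=1}^n(n/a)^{1/2}\|P_a\mu\|_2^2,\qquad B:=\theta^{-1/2}.$$
Let $\mu$ be a probability with $\mathcal E_n(\mu)\le B$, and let $\nu:=\mu Z_{0,n}$. We will select a random measure $\nu'\le\nu$ whose mass $X$ satisfies
$$\mathcal E_{2n}(\nu'/X)\le B\quad\text{a.s.},\qquad\mathbb E[X^{-1/10}]\le1+C\theta^{1/8}.\tag{10.1}$$

This suffices. Indeed, $\mathcal E_m(p_m)\le C\le B$, so (10.1) can be iterated over the time blocks $(2^{j-1}m,2^jm]$. This gives
$$\mathbb E\big[Z^{(m)}_{2^jm}(1)^{-1/10}\big]\le(1+C\theta^{1/8})^j,$$
and the right side is at most $2^{j/1000}$ for small $\theta$. Intermediate times are covered because a negative power of a positive martingale is a submartingale. For $m=0$, start at time $1$: every probability has $\mathcal E_1\le1$, and $\mathbb E[W_1^{-1/10}]\le C$.

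**(b) A first attempt.** Put $e(a):=\|P_a\mu\|_2^2$. The second-moment expansion and Lemma 8.1(i) give
$$\operatorname{Var}\nu(1)\le C\theta n^\theta\sum_{a\le n}e(a),\qquad\mathbb E\|P_b\nu\|_2^2=e(n+b)+\sum_{a\le n}e(a)H(n-a,b).\tag{10.2}$$
By Lemma 8.1(ii),
$$\sum_{b\le2n}(n/b)^{1/2}H(n-a,b)\le C\theta\Big(\frac n{n-a+1}\Big)^{1-\theta}.$$
Treating $a\le n/2$ and $a>n/2$ separately, we obtain
$$\mathbb E[\mathcal E_{2n}(\nu)]\le Cn^{1+\theta}\sup_{a>n/2}e(a)+C\theta n^\theta\sum_{a\le n}e(a).\tag{10.3}$$
Since $e(a)\le q_a$ and $\mathcal E_n(\mu)\le B$, we have $\operatorname{Var}\nu(1)\le C\theta^{1/2}$ and $\mathbb E[\mathcal E_{2n}(\nu)]\le C$.

Declare the first attempt successful if $\nu(1)\ge1-\theta^{1/8}$ and $\mathcal E_{2n}(\nu)\le B/4$. It fails with probability at most $C\theta^{1/4}$. When it succeeds, we take $\nu'=\nu$.

**(c) Reserves sent away by a long jump.** For $R\ge1$, put $\Delta:=Rn^{1+\theta}$ and $k:=\lceil n/R\rceil$. Restrict the partition function to the event that one of the first $k$ steps exceeds $\Delta$ in size. By (2.1), this event has probability
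$$\pi_R\asymp k\Delta^{-\alpha}\ge R^{-2}.$$
Write the restricted measure as $\pi_R\nu_R\le\nu$, so that $\mathbb E[\nu_R(1)]=1$.

The conditioned path law is at most $Ck^{-1}\sum_{i\le k}\mathbf Q_i$. Here $\mathbf Q_i$ is the law of the walk whose $i$th step is conditioned to exceed $\Delta$ in size. By (2.1), that step has point probabilities at most $C/\Delta$.

In the second-moment expansion under $\mathbf Q_i\otimes\mathbf Q_{i'}$, with $i\le i'$, split the collision times among $[1,i)$, $[i,i')$ and $[i',n]$. The nonempty configurations in the first range have total weight at most
$$C\theta n^\theta\sum_{a<k}e(a)\le C\theta BR^{-1/2}\le CR^{-1/2}.$$
In each of the other two ranges, the first collision has conditional probability at most $C/\Delta$, and the later ones carry the usual factors $q$. The nonempty configurations in each of these ranges therefore weigh at most $C/R$. It follows that
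$$\operatorname{Var}\nu_R(1)\le CR^{-1/2}.$$

For the energy, the first two ranges contribute a bounded factor. The third range, together with the extra collision at time $n+b$, is estimated by (10.2) and (10.3) with $e\equiv C/\Delta$. This gives
$$\mathbb E[\mathcal E_{2n}(\nu_R)]\le C/R.$$
Declare attempt $R$ successful if $\nu_R(1)\ge1/2$ and $\mathcal E_{2n}(\nu_R)\le B/4$. It fails with probability at most $CR^{-1/2}$.

**(d) Conclusion.** If the first attempt fails, take $\nu'=\pi_R\nu_R$ for the first successful $R\in\{1,2,4,\dots\}$. Such an $R$ exists almost surely, and the energy bound in (10.1) holds by construction.

Since $\mathbb P(X<cR^{-2})\le CR^{-1/2}$, we have $\mathbb E[X^{-1/5}]\le C$. The Cauchy–Schwarz inequality then gives
$$\mathbb E[X^{-1/10}]\le(1-\theta^{1/8})^{-1/10}+C\theta^{1/8}\le1+C\theta^{1/8}.$$
This proves (10.1). ∎

## 11. Proof of Proposition 7.2

Put $k:=\lfloor\log_2(n/m)\rfloor$ and $t_j:=2^jm$. We may assume $k\geq1$, since otherwise Lemma 6.3 suffices. Consider the *blocks* $I_j:=(t_{j-1},t_j]$ for $1\le j\le k$. The idea is that noise in many blocks is costly in $L^2$, while each noiseless block contracts a determinant.

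**(a) Expanding over blocks.** Let $X$ be any of the four partition functions in $D$. For $\mathcal S\subset\{1,\dots,k\}$, let $X_{\mathcal S}$ be the sum of the terms $Z_\Gamma$ for which $\Gamma$ meets exactly the blocks indexed by $\mathcal S$. Switching off the noise in the blocks not indexed by $\mathcal T$ turns $X$ into
$$X^{\mathcal T}=\sum_{\mathcal S\subset\mathcal T}X_{\mathcal S},$$
and turns $D$ into a determinant $D^{\mathcal T}$. By inclusion–exclusion,
$$\sum_{\mathcal S\cup\mathcal S'=\mathcal T}X_{\mathcal S}X'_{\mathcal S'}=\sum_{\mathcal T'\subset\mathcal T}(-1)^{|\mathcal T\setminus\mathcal T'|}X^{\mathcal T'}X'^{\,\mathcal T'}.$$
Consequently, for any $\varepsilon>0$,
$$\mathbb E|D|\le\sum_{|\mathcal T|\le\varepsilon k}\;\sum_{\mathcal T'\subset\mathcal T}\mathbb E|D^{\mathcal T'}|\;+\;2\cdot4^k\max\|X_{\mathcal S}\|_2\|X'_{\mathcal S'}\|_2.\tag{11.1}$$
The maximum is over the two products $XX'$ in $D$ and over $|\mathcal S|+|\mathcal S'|>\varepsilon k$.

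**(b) Many noisy blocks.** By (5.2),
$$\|X_{\mathcal S}\|_2^2\le1_{\{\mathcal S=\empt\,\}}+\mathbf E\Big[\,\big|\tau\cap[1,3n]\big|\;;\ \tau_1>m',\ \tau\text{ meets }I_j\text{ for all }j\in\mathcal S\Big].$$
By Lemma 8.1(ii), a renewal started from a point of $I_j$ meets a given $I_{j'}$ with $j'\ge j+2$ with probability at most $C\theta$. The set $\mathcal S$ contains at least $|\mathcal S|/2$ pairwise nonadjacent indices. By the strong Markov property, the conditional probability given $\tau_1$ of meeting all the required blocks is at most $(C\theta)^{|\mathcal S|/2-1}$.

Given $\tau_1$, the second moment of $|\tau\cap[1,3n]|$ is at most $Cn^{2\theta}$, by Lemma 8.1(i). Also $\mathbf P(\tau_1>m')\le Cm^{-\theta}$. The conditional Cauchy–Schwarz inequality yields
$$\|X_{\mathcal S}\|_2^2\le C_\theta\,2^{\theta k}(C\theta)^{|\mathcal S|/4}.\tag{11.2}$$

**(c) Few noisy blocks.** We show that
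$$\mathbb E|D^{\mathcal T}|\le C^{|\mathcal T|+1}\,2^{-k/8}.\tag{11.3}$$
For $u\ge m$, let $\nu_u$ and $\nu'_u$ be the unnormalized endpoint measures of $Z^{(m')}_u$ and $Z^{(m)}_u$, with the noise switched off as in $D^{\mathcal T}$. Put
$$F_u:=\nu_u\otimes\nu'_u-\nu'_u\otimes\nu_u.$$
This function on $\mathbb Z^2$ evolves by the kernel $Z\otimes Z$, and its sum is zero. For $m\le u\le n$,
$$D^{\mathcal T}=\sum_{x,x'}F_u(x,x')\,Z_{u,t}(x,\psi)\,Z_{u,n}(x',1).$$
Define the weights and norms
$$w_u(x):=1+\big(|x|/u^{1+\theta}\big)^{1/8},\qquad\|F\|_{(u)}:=\sum_{x,x'}|F(x,x')|\,w_u(x)w_u(x').$$
Consider $i\geq1$ consecutive blocks, running from time $u$ to time $u'=2^iu$.

*Suppose that all of them are noiseless.* Write $\bar p:=p_{u'-u}$ and $z:=|x|/(u')^{1+\theta}$. We claim that
$$\sum_y|\bar p(y-x)-\bar p(y)|\,w_{u'}(y)\le Cz^{1/8}\le C2^{-i/8}w_u(x).$$
For $z\ge1$ this follows from the moment bound in (5.1). For $0<z<1$, split the sum at $|y|=R(u')^{1+\theta}$. The gradient and moment bounds in (5.1) give $CzR^{9/8}+CR^{-3/8}$, and we take $R=2z^{-1/2}$.

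Since $F_u$ has sum zero, we may subtract $\bar p\otimes\bar p$ from its transition kernel. The claim then gives
$$\|F_{u'}\|_{(u')}\le C2^{-i/8}\|F_u\|_{(u)}.\tag{11.4}$$

*Suppose only that the first of them is noiseless.* Hölder's inequality gives
$$Z_{u,u'}(x,w_{u'})^2\le Z_{u,u'}(x,w_{u'}^4)^{1/2}\,Z_{u,u'}(x,1)^{3/2}.$$
By (5.1), $\mathbb E[Z_{u,u'}(x,w_{u'}^4)]\le Cw_u(x)^4$. By Lemma 6.3, applied after the noiseless block, $\mathbb E[Z_{u,u'}(x,1)^3]\le C2^i$. Hence $\mathbb E[Z_{u,u'}(x,w_{u'})^2]\le C2^iw_u(x)^2$, and so
$$\mathbb E\big[\|F_{u'}\|_{(u')}\,\big|\,\mathcal F_u\big]\le C2^i\,\|F_u\|_{(u)}.\tag{11.5}$$

The same estimate handles the two ends. Since $\|p_{m'}\|_\infty^\alpha\le C/m$, it gives $\mathbb E\|F_{t_i}\|_{(t_i)}\le C2^i$ for $0\le i\le k$. It also gives
$$\mathbb E\big[\,|D^{\mathcal T}|\,\big|\,\mathcal F_u\big]\le C2^i\|F_u\|_{(u)}$$
when $u=t_{k-i}$ and the block following $u$ is noiseless.

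Call block $j$ *quiet* if neither $j$ nor $j+1$ belongs to $\mathcal T\cup\{k+1\}$. All but at most $2|\mathcal T|+1$ blocks are quiet, and the block following a quiet block is noiseless. Apply (11.4) to each maximal run of quiet blocks. Apply (11.5), or its versions for the two ends, to the remaining runs. There are $O(|\mathcal T|+1)$ runs, so (11.3) follows. If no block is quiet, then $k\le2|\mathcal T|+1$, and (11.3) follows from the bound $\mathbb E|D^{\mathcal T}|\le C2^k$ given by Lemma 6.3.

**(d) Conclusion.** The constant in (11.3) is independent of $\theta$. We can therefore fix $\varepsilon>0$, independently of $\theta$, so that
$$\sum_{|\mathcal T|\le\varepsilon k}(2C)^{|\mathcal T|}\le2^{k/16}.$$
The first term in (11.1) is then at most $C2^{-k/16}$. By (11.2), the second term is at most $C_\theta\,8^k(C\theta)^{\varepsilon k/8}$, which is at most $C_\theta2^{-k}$ when $\theta$ is small. Since $2^{-k}\le2m/n$, the proposition follows. ∎
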